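# Universality of cutoff and of the Tracy–Widom profile for asymmetric exclusion on a segment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exclusion process on a segment of $N$ sites, with any irreducible finite-range jump law of non-zero mean. Beyond nearest-neighbour jumps, this chain is in general not reversible, no exact solution is available, and its equilibrium is not explicit. We prove that it has cutoff with a window of order $N^{1/3}$, and that the limit profile is given by the GUE Tracy–Widom law. The jump law enters the answer only through its mean. We also prove cutoff for the associated card shuffles. The proof uses analytic continuation in the jump rates, a barrier method at the scale of the fluctuations, and a multiscale analysis of the shocks created by the two walls.

## 1. Introduction

A driven particle system in a closed container relaxes by piling its particles against one wall. For the asymmetric simple exclusion process (ASEP) on $N$ sites, this takes a time of order $N$ [BBHM]. Labbé and Lacoin [LL] proved that the relaxation is abrupt: there is cutoff, at the time when the solution of the Burgers equation comes to rest. They conjectured that the window has order $N^{1/3}$, with the same profile as for the totally asymmetric process (TASEP). Bufetov and Nejjar [BN] confirmed this, and the profile is the GUE Tracy–Widom law.

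Neither answer refers to microscopic details, and [LL] is motivated by the belief that cutoff is the rule among natural particle systems. The proofs, however, are tied to nearest-neighbour jumps. Cutoff was obtained from reversibility, an order-preserving height function and Hopf–Cole eigenfunctions. The profile also required a Hecke algebra symmetry and exact formulas. All of these tools are lost when jumps of length two are allowed.

We show that the cutoff, its location, its window and its profile are the same for all finite-range exclusion processes with a drift. The proof has three parts.

- On the line and close to equilibrium, we compare the process with the TASEP. Probabilities are bounded holomorphic functions of a parameter interpolating between the two generators. Their Taylor coefficients at the TASEP are small, because a local perturbation matters only if it is remembered both forward and backward in time.
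- The worst initial condition is far from equilibrium. We reach it with a barrier argument which is accurate at scale $N^{1/3}$.
- The walls create two shocks, whose collision ends the relaxation. We show that they do not disturb the region between them, and that they leave no particle behind.

## 2. Model and results

### 2.1. The exclusion process

Let $p:\mathbb Z\setminus\{0\}\to[0,\infty)$ be supported in $[-R,R]$ and have non-zero mean. After a reflection and a change of time unit,
$$\sum_v v\,p(v)=1 .$$
We place $k$ particles on $\{1,\dots,N\}$. A particle at $x$ jumps to an empty site $y$ of the segment at rate $p(y-x)$. We assume:

**(H)** The support of $p$ generates the group $\mathbb Z$, and either $p(1)>0$ or $p(v)>0$ for some $v<0$.

This assumption is necessary. Without it, either the number of particles in each residue class of some modulus is conserved, or there are several absorbing states. Under (H), and for $N>2R$, the invariant law $\pi_{N,k}$ is unique (see Section 3.1). Writing $P^\xi_t$ for the law at time $t$ started from $\xi$, we set
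$$d_{N,k}(t)=\max_\xi\|P_t^\xi-\pi_{N,k}\|_{TV},\qquad T_{N,k}=\big(\sqrt k+\sqrt{N-k}\big)^2,\qquad \gamma_\alpha=\frac{(\sqrt\alpha+\sqrt{1-\alpha})^{4/3}}{(\alpha(1-\alpha))^{1/6}} .$$
Let $F$ be the GUE Tracy–Widom distribution function.

**Theorem 1.** *Assume (H), and let $k/N\to\alpha\in(0,1)$. For every $s\in\mathbb R$,*
$$\lim_{N\to\infty} d_{N,k}\big(T_{N,k}+s\,\gamma_\alpha N^{1/3}\big)=1-F(s).$$

### 2.2. Biased card shuffling with long swaps

Consider $N$ cards labelled from $1$ to $N$. For each ordered pair of positions $(x,y)$, at rate $p(y-x)$, arrange the two cards there so that the higher label is at $y$. For $R=1$ this is the biased shuffle of [BBHM, LL]. The positions of the $k$ highest cards perform the exclusion process above.

**Theorem 2.** *Assume (H). For every $\varepsilon\in(0,1)$, the $\varepsilon$-mixing time of this shuffle is $2N+O(N^{1/3}\log^3N)$. In particular the shuffle has cutoff.*

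For $R=1$, Zhang [Zh] showed that the profile of the shuffle is the GOE Tracy–Widom law. We do not determine it for general $p$.

### 2.3. Related work

Besides [BN, Zh], Tracy–Widom profiles are known for the ASEP with one open boundary [HS]. All these results rest on exact solvability. For adjacent swaps with label-dependent biases, Gheissari, Lee and Vigoda [GLV] proved pre-cutoff. Hermon, Kozma and Salez [HKS] proved a universal cutoff theorem for exclusion processes with uniform equilibrium, where the mechanism is different. For finite-range jumps with a drift, Bramson and Mountford [BM] constructed blocking measures on $\mathbb Z$. To our knowledge, cutoff on the segment was open for these processes, even at first order.

The comparison of finite-range exclusion with the TASEP through a sector condition [Va] goes back to Sethuraman [Se] and to Quastel and Valkó [QV]. Quastel and Sarkar [QS] applied it to transition probabilities. In the form recorded in [DZ], their theorem gives the KPZ fixed point for random initial data in a regime perturbative around the TASEP. We need a fixed $p$ and the step initial condition, and we do not use that theorem.

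We borrow several other ideas. Approximate monotonicity of height functions comes from [BM] and from Dauvergne and Zhang [DZ, Section 7.3]. The latter also use the two-species stationary measure within an exchange argument. The use of nearly stationary data to dominate other data appears in [QS, ACH]. The barrier method is the usual one for monotone schemes [BS]. The overall plan, which is to follow the hydrodynamic profile and then locate the leftmost particle, is that of [LL].

### 2.4. Organization

Section 3 contains the coupling tools and the facts we need about the TASEP. In Section 4 we state four propositions and deduce the two theorems. The propositions are proved in Sections 5, 6 and 7, which correspond to the three parts described above. Approximate monotonicity is proved in the appendix.

## 3. Technical preliminaries

### 3.1. Notation and graphical construction

Unless stated otherwise, densities lie in a fixed compact subset of $(0,1)$, and the constants $c,C$ may depend on this set and on $p$. An event holds *with overwhelming probability* (w.o.p.) at scale $n$ if its complement has probability $O(n^{-A})$ for every $A$. Polynomially related scales give the same notion, and the default scale is $N$ or the time horizon $T$. Positions and vertical shifts are rounded without mention.

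Draw arrows from $x$ to $y$ at the times of independent Poisson processes of rate $p(y-x)$. A particle follows an arrow if the target is empty. On the segment, only the arrows with both ends in the segment are used. All processes are driven by the same arrows.

In this coupling, discrepancies between two configurations move or annihilate in pairs of opposite sign, and a common arrow never creates one. A single discrepancy is a *second-class particle*. We often use *finite speed of propagation*: if $r\ge Ct$, then outside an event of probability $Ce^{-cr}$, the evolution at a site up to time $t$ depends only on the data and arrows within distance $r$.

Any two sites of an interval of length at least $2R$ are joined, in one direction or the other, by a self-avoiding path in that interval with steps in the support of $p$. This is clear if $p(1)>0$. Otherwise the support generates $\mathbb Z$ as a semigroup. Write the displacement as a sum of steps, take positive steps in the left half of the interval and negative steps in the right half until one kind is exhausted, and erase loops.

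Arrows applied along such a path in the order of a bubble sort make any two configurations monotone along the path, hence comparable there. This gives:

**Sorting property.** *If an interval of length at least $2R$ contains two opposite discrepancies, a sequence of arrows in it, of length bounded in terms of the interval, forces an annihilation.*

Thus any two copies on the segment merge, and the invariant laws of Section 2 are unique.

### 3.2. Height functions and approximate monotonicity

A configuration $\eta$ is encoded by a height function with $h(x)-h(x-1)=2\eta(x)-1$ and $h(x)\equiv x \pmod 2$. A jump from $x$ to $y>x$ lowers $h$ by $2$ on $[x,y-1]$, and the reverse jump raises it by $2$ there.

On $\mathbb Z$ the Bernoulli product law $\nu_\rho$ is invariant [Li]. With $h_0(0)=0$, the mean height is
$$\Pi_\rho(t,x)=(2\rho-1)x-2\rho(1-\rho)t .$$
A *plane of density $\rho$* is $\Pi_\rho$ plus a constant. Planes solve $\partial_t\varphi+\frac12(1-(\partial_x\varphi)^2)=0$. We write $\chi=1-2\rho$ for the characteristic speed and $\bar h=h-\Pi_\rho$. Note that
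$$\Pi_{\rho+\delta}-\Pi_\rho=2\delta(x-\chi t)+2\delta^2t. \tag{3.1}$$

Long jumps do not preserve the order of height functions, but they nearly do.

**Proposition 3.** *Let $h,h'$ be two processes, each on $\mathbb Z$ or on the segment, with initial data independent of the arrows. Let $I$ be an interval of length at most $n^{10}$ on which both are defined. W.o.p. at scale $n$, for every domain $D=\{0\le t\le t_1,\ a(t)\le x\le b(t)\}\subset[0,n^{10}]\times I$ with $a,b$ continuous,*
$$\max_D\,(h-h')\le\max_{\partial D}\,(h-h')+\log^2n,$$
*where $\partial D$ consists of the bottom and the two sides of $D$.*

On $\mathbb Z$ it follows that $h_t(x)\le h'_t(x)+\log^2n$ w.o.p. as soon as $h_0\le h_0'$ within distance $Ct+\log^2n$ of $x$. Indeed, by finite speed of propagation we may make the two configurations equal outside this interval and take the sides of $D$ far away.

### 3.3. The totally asymmetric case

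In the TASEP, a ring of the clock at $y$ replaces $h(y)$ by $\max\{h(y-1),h(y+1)\}-1$. Consider paths from $(s,x)$ to $(t,y)$ which move forward in time, make instantaneous nearest-neighbour steps and avoid all rings. Let $d(s,x;t,y)$ be the least number of steps of such a path. The update rule gives
$$h_t(y)=\max_x\{h_s(x)-d(s,x;t,y)\}. \tag{3.2}$$
So the TASEP preserves order, commutes with maxima and is a contraction for the supremum norm.

Fix $t$ and write $D_y(x)=-d(0,x;t,y)$. For a height function $g$, the function $W(x)=\max_z\{g(z)+D_z(x)\}$ is a TASEP started from $g$ and run for time $t$ with the clocks reversed. We call it the *dual evolution* of $g$. For $x<x'$,
$$\begin{aligned} D_y(x')-D_y(x)&\le W(x')-W(x)&&\text{if a maximizer for }W(x)\text{ is}\ge y,\\ D_y(x')-D_y(x)&\ge W(x')-W(x)&&\text{if a maximizer for }W(x')\text{ is}\le y.\end{aligned}\tag{3.3}$$
For the first line, let $z\ge y$ be the maximizer. Shortest paths from $x$ to $z$ and from $x'$ to $y$ meet. Exchanging their ends gives $D_y(x')-D_y(x)\le D_z(x')-D_z(x)\le W(x')-W(x)$. The second line is symmetric.

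We use three known facts.

- **(T1)** [EJS, EGO, LS] For the TASEP started from $\nu_\rho$, $t\ge1$ and $0\le s\le t^{2/3}$, we have $\mathbb P(|\bar h_t(\chi t)-\bar h_0(0)|\ge st^{1/3})\le Ce^{-cs^{3/2}}$.
- **(T2)** [Jo, Jn] Let $c_\rho=2(\rho(1-\rho))^{2/3}$. If $T\to\infty$ and $\rho$ converges in $(0,1)$, then $\big(-d(0,0;T,\chi T)-\Pi_\rho(T,\chi T)\big)/(c_\rho T^{1/3})$ converges in law to $F$.
- **(T3)** [An, FM] For $\rho_-<\rho_+$ there is a translation-invariant pair $(\eta^-,\eta^+)$ with marginals $\nu_{\rho_-},\nu_{\rho_+}$, stationary for two TASEPs with common clocks, in which $(\eta^+(x))_{x\le0}$ is independent of $(\eta^-(x))_{x>0}$.

In (T3), $\eta^+$ and $\eta^-$ are the services and the departures of a queue whose time runs from right to left. The independence holds because future services are independent of past departures.

**Lemma 4.** *Fix $C_1$. For the TASEP started from $\nu_\rho$ and $0<w\le C_1t$, outside an event of probability $Ce^{-cw^3/t^2}$,*
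$$\max_{|x-y+\chi t|\ge w}\{h_0(x)+D_y(x)\}\le h_t(y)-cw^2/t .$$

*Proof.* Take $y=\chi t$ and $h_0(0)=0$. Let $\delta=c_1w/t$ with $c_1$ small. Add particles independently to obtain a stationary process $h^+$ of density $\rho+\delta$ with $h^+_0(0)=0$. Outside an event of probability $Ce^{-c\delta w}$, we have $h_0\le h_0^+-\delta w$ on $[w,\infty)$. The maximum over $x\ge w$ is then at most $h_t^+(y)-\delta w$.

By (3.1), (T1) and Hoeffding's inequality on an interval of length $2\delta t$, we have $h_t^+(y)-h_t(y)\le3\delta^2t\le\delta w/2$ outside an event of probability $Ce^{-c\delta^3t}$. The range $x\le -w$ is symmetric. ∎

For $K\ge0$, the *kinked law* with parameters $(\rho,K,T)$ is the product law with density $\rho+KT^{-1/3}$ on $x\le0$ and $\rho-KT^{-1/3}$ on $x>0$, with $h_0(0)=0$. We set
$$Z=T^{-1/3}\,\bar h_T(\chi T),\qquad Z^*=T^{-1/3}\sup\{|\bar h_t(x)|:\ t\le T,\ |x-\chi t|\le T^{2/3}\}.$$

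**Lemma 5.** *For the TASEP started from the kinked law:*

*(a) $\mathbb P(Z^*>s)\le C_Ke^{-c_Ks}$ for $s\le T^{1/3}$;*

*(b) $\lim_{K\to\infty}\limsup_{T\to\infty}|\mathbb P(Z\le c_\rho r)-F(r)|=0$ for every $r$, uniformly in $\rho$.*

*Proof.* (a) Let first $K=0$. Use the coordinates $(t,x-\chi t)$ and the grids of mesh $8^{-j}T\times4^{-j}T^{2/3}$, which have $O(32^j)$ points. By (T1), Hoeffding's inequality and Poisson tails, an increment of $\bar h$ between neighbouring points of grid $j$ exceeds $s(j+1)2^{-j}T^{1/3}$ with probability at most $Ce^{-cs(j+1)}$. Sum over $j$ until the mesh is of order one. Below that scale, use that $h$ is Lipschitz in space and monotone in time.

For $K>0$, call the process $g$. Couple it monotonically with stationary processes $h,h^\pm$ of densities $\rho$ and $\rho\pm T^{-1/3}$, all vanishing at the origin. Then $g\le h$. Outside an event of probability $Ce^{-cs}$,
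$$h\le\max\{g+C_KsT^{1/3},\ h^+-10sT^{1/3},\ h^--10sT^{1/3}\}$$
at time $0$, the first term covering $|x|\le10sT^{2/3}$. By (3.2) this inequality persists. By (3.1) and the case $K=0$, outside an event of probability $Ce^{-cs}$ the last two terms are smaller than $h$ on the region defining $Z^*$. There $g\ge h-C_KsT^{1/3}$.

(b) Let $t=T$ and $y=\chi T$. Clearly $g_T(y)\ge D_y(0)$. Let $W^\pm$ be dual evolutions of stationary data of densities $1-\rho\pm K_1T^{-1/3}$. By Lemma 4, with probability $1-Ce^{-cK_1^3}$, the maximizer for $W^+(0)$ is to the right of $y$ and the one for $W^-(0)$ is to its left. Then (3.3) gives
$$g_T(y)-D_y(0)\le\max_\pm\ \max_{\pm x\ge0}\{g_0(x)+W^\pm(x)-W^\pm(0)\}.$$
These are maxima of random walks with drift $-2(K-K_1)T^{-1/3}$, so they have mean at most $CT^{1/3}/(K-K_1)$. Take $K_1=K/2$ and apply (T2). ∎

## 4. From the line to the mixing times

### 4.1. Fluctuations on the line

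The *localized* kinked law is obtained by resetting the density to $\rho$ for $|x|>2T^{2/3}(\log T)^{3/4}$. Its density $\mathcal D$ with respect to $\nu_\rho$ satisfies
$$\nu_\rho(\mathcal D^2)\le\exp\big(C_K(\log T)^{3/4}\big). \tag{4.1}$$
By Cauchy–Schwarz, what holds w.o.p. under $\nu_\rho$ also holds w.o.p. under this law.

**Proposition 6.** *Start the process with rates $p$ on $\mathbb Z$ from the kinked law, localized or not. Then:*

*(a) for every $A$, $\mathbb P(Z^*>s)\le C_{A,K}\,s^{-A}$ for $1\le s\le T^{1/3}$;*

*(b) the conclusion of Lemma 5(b) holds.*

Let $u(t,x)=-t/2-x^2/(2t)$.

**Proposition 7.** *Start the process on $\mathbb Z$ from $h_0(x)=-|x|$. If $T\to\infty$ and $\rho$ converges in $(0,1)$, then for every $r$*
$$\liminf\ \mathbb P\big(h_T(\chi T)>u(T,\chi T)+rc_\rho T^{1/3}\big)\ge1-F(r).$$

### 4.2. The effect of the walls

On the segment we normalize $h(0)=0$. With $x_*=N-k$, the highest and lowest height functions are
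$$\wedge(x)=k-|x-k|,\qquad \vee(x)=|x-x_*|-x_* .$$
We extend $h$ by $\vee$ outside the segment. Let $\mathcal A_n$ be the set of height functions equal to $\vee$ outside $[x_*-n,x_*+n]$. Every configuration belongs to $\mathcal A_N$.

**Proposition 8.** *There is $C_0$ such that, uniformly in $N$ and $k$, a process started in $\mathcal A_n$ is in $\mathcal A_{n/2}$ at time $C_0n$, w.o.p. at scale $n$.*

For $k/N$ in a compact subset of $(0,1)$, put $T=T_{N,k}$ and $\rho=\sqrt k/(\sqrt k+\sqrt{N-k})$. A direct computation gives
$$x_*=k+\chi T,\qquad k+u(T,\chi T)=k+\Pi_\rho(T,\chi T)=\vee(x_*),\qquad 2\rho(1-\rho)\gamma_{k/N}N^{1/3}=c_\rho T^{1/3}. \tag{4.2}$$

**Proposition 9.** *Let $h$ be the process on the segment, with any initial condition. Let $h^\rho$ be the process on $\mathbb Z$ started from $\nu_\rho$ with $h_0^\rho(k)=k$. W.o.p., for every integer $t$ with $|t-T|\le N^{1/2}$,*
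$$h_t^\rho(x_*)\le\vee(x_*)\quad\Longrightarrow\quad h_t\in\mathcal A_{N^{1/4}} .$$

Proposition 8 replaces the explicit equilibrium and the eigenfunction used in [LL].

**Lemma 10.** *Uniformly in $k$, $\pi_{N,k}(\mathcal A_{N^{1/4}})\to1$, and two copies started in $\mathcal A_{N^{1/4}}$ merge by time $N^{0.3}$ w.o.p.*

*Proof.* For the first claim, start from $\pi_{N,k}$ and apply Proposition 8 with $n=N,N/2,\dots$

For the second, let $n=N^{1/4}$. W.o.p. both copies are in $\mathcal A_n$ at all multiples of $C_0n$ up to time $N$. Starting at such a time, iterate Proposition 8 down to a large constant scale $n_0$. With probability at least $1/2$, both copies are in $\mathcal A_{n_0}$ after a deterministic time of at most $2C_0n$. By the sorting property, they then merge within one unit of time with probability bounded below. There are at least $cN^{0.05}$ successive attempts before time $N^{0.3}$. ∎

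### 4.3. Proof of Theorem 1

*Lower bound.* Let $t=T+s\gamma_\alpha N^{1/3}$. Start $h$ on the segment and $h'$ on $\mathbb Z$, both from $\wedge$. At the two ends of the segment $h'\le\wedge=h$ at all times, so $h\ge h'-\log^2N$ w.o.p. by Proposition 3. By (4.2),
$$k+u(t,x_*-k)-\vee(x_*)=-(s+o(1))\,c_\rho T^{1/3}.$$
Apply Proposition 7 at time $t$ in the direction $(x_*-k)/t$. For every $\varepsilon>0$, with probability at least $1-F(s+\varepsilon)-o(1)$, we get $h_t(x_*)\ge\vee(x_*)+c\varepsilon N^{1/3}$, and therefore $h_t\notin\mathcal A_{N^{1/4}}$. By Lemma 10, $\liminf d_{N,k}(t)\ge1-F(s)$.

*Upper bound.* Let $t=\lceil T+(s-\varepsilon)\gamma_\alpha N^{1/3}\rceil$. Let $g$ start from the localized kinked law, translated so that its apex is at the point $(k,k)$. By (4.1), Proposition 9 holds with $g$ in place of $h^\rho$. With Lemma 10 this gives
$$d_{N,k}(t+N^{0.3})\le\mathbb P\big(g_t(x_*)>\vee(x_*)\big)+o(1).$$
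By (4.2), the modulus of continuity in Lemma 12(i) below, and Hoeffding's inequality in space, w.o.p.
$$g_t(x_*)-\vee(x_*)=T^{1/3}\big(Z-c_\rho(s-\varepsilon)+o(1)\big).$$
Use Proposition 6(b), and let $K\to\infty$ and then $\varepsilon\to0$. Since $d_{N,k}$ is non-increasing, the theorem follows. ∎

### 4.4. Proof of Theorem 2

The lower bound follows from Theorem 1 with $k=\lfloor N/2\rfloor$. For the upper bound, run two decks with the same arrows. They have merged once their $N-1$ projections have. Fix a small $\delta>0$.

Let $\delta N\le k\le(1-\delta)N$ and $t_k=\lceil T_{N,k}+N^{1/3}\log^3N\rceil$. By Lemma 12(i), w.o.p. $h^\rho_{t_k}(x_*)\le\vee(x_*)$. By Proposition 9 and Lemma 10, the $k$-th projections merge by time $t_k+N^{0.3}$ w.o.p. Recall that $T_{N,k}\le 2N$.

For $k<k_1=\lceil\delta N\rceil$, the $k$ highest cards are among the $k_1$ highest. So at time $t_{k_1}\le(1+3\sqrt\delta)N$ the $k$-th projections are in $\mathcal A_{2\delta N}$. By Proposition 8 and Lemma 10, they merge w.o.p. within a further time $4C_0\delta N+N^{0.3}$. This is before $2N$ if $\delta$ is small. The case $k>(1-\delta)N$ is symmetric, and a union bound over $k$ concludes. ∎

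## 5. Comparison with the TASEP

In this section $T$ is large and $M=\log T$.

### 5.1. Complex jump rates

Let $L$ be the generator with rates $p$, and $L_0$ that of the TASEP. A *schedule* is a piecewise constant function $\theta$ on $[0,T]$. It defines the generator $L_0+\theta(t)B$ at time $t$, where $B=L-L_0$.

If $\theta$ takes values in $[0,1]$, we call it *real*. It then defines an exclusion process which preserves $\nu_\rho$. After the map $h\mapsto-h$, the time reversal of this process is the process of density $1-\rho$ with the reversed schedule.

For analytic statements we work on a ring of $\lceil T^3\rceil$ sites, where all generators are bounded. The ring and the line can be coupled so as to agree up to time $T$ on a given interval of length $3T^2$, outside an event of probability $e^{-T^2}$. This remains true when $T$ extra arrows are inserted. We therefore pass freely from one to the other. Let $\mu$ be the product of the counting measure for $h(0)$ and of $\nu_\rho$. It is invariant for $L$ and $L_0$.

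Let $J_{x,y}$ be the generator of the jump from $x$ to $y$ at rate one. Since $p$ has mean one, $B=\sum_xB_x$ with
$$B_x=\sum_{v\ge1}p(v)\Big(J_{x,x+v}-\sum_{i=0}^{v-1}J_{x+i,x+i+1}\Big)+\sum_{v\ge1}p(-v)\Big(J_{x+v,x}+\sum_{i=0}^{v-1}J_{x+i,x+i+1}\Big).$$
Fixing the heights outside $[x,x+R-1]$ defines a finite class of configurations, on which $\mu$ is uniform and $B_x$ acts as a matrix. Its row sums vanish. Its column sums vanish too, because those of $J_{x,y}$ equal $\eta(y)-\eta(x)$ and telescope. So in $\langle f,B_xg\rangle_\mu$ we may subtract from $f$ and $g$ their values at any one element of the class. This gives
$$|\langle f,B_xg\rangle_\mu|\le C\max_{\pi,\pi'}\int|f(\pi h)-f(h)|\,|g(\pi'h)-g(h)|\,d\mu, \tag{5.1}$$
where $\pi,\pi'$ range over the permutations of the occupation variables in $[x,x+R]$.

**Lemma 11.** *There is $r_0\in(0,1)$, depending only on $p$, such that every schedule with values in $\mathcal U=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<r_0\}$ generates contractions of $L^2(\mu)$.*

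*Proof.* Let $\mathcal E(f)=\sum_y\int|f(h^{y,y+1})-f(h)|^2d\mu$, where $h^{x,y}$ is obtained by exchanging $\eta(x)$ and $\eta(y)$. By (5.1), $|\langle f,Bf\rangle|\le C\mathcal E(f)$. On the other hand,
$$-\operatorname{Re}\langle f,Lf\rangle=\frac14\sum_{x,v}p(v)\int|f(h^{x,x+v})-f(h)|^2d\mu\ge c\,\mathcal E(f),$$
since by (H) an adjacent transposition is a bounded product of transpositions with lengths in the support of $p$. The same bound holds for $L_0$, hence for convex combinations of $L_0$ and $L$. Thus $\operatorname{Re}\langle f,(L_0+zB)f\rangle\le0$ on $\mathcal U$ if $r_0$ is small. ∎

We use Lemma 11 through the following principle. Suppose that $G$ is holomorphic on $\mathcal U$, that $|G|\le A$ with $A\ge 1$, and that its Taylor coefficients at $0$ of orders $0,\dots,\ell_0$ are at most $2^{-\ell_0}$ in modulus. Then
$$|G(1)|\le CA\,2^{-c\ell_0}. \tag{5.2}$$
Indeed, Cauchy's estimates give $|G|\le CA2^{-\ell_0}$ on $\{|z|\le r_0/2\}$, and the two-constants theorem carries this to the point $1$.

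### 5.2. A priori estimates

**Lemma 12.** *Consider any real schedule, with initial law $\nu_\rho$ and $h_0(0)=0$.*

*(i) W.o.p., $|\bar h_t(x+\chi(t-s))-\bar h_s(x)|\le CM^2(1+t-s)^{1/3}$ for all $s\le t\le T$ and $|x|\le T^2$.*

*(ii) A second-class particle started at $0$ satisfies, for $1\le t\le T$,*
$$\mathbb P(|X_t-\chi t|\ge w)\le T^C\exp\big(-c\min(w^3/t^2,w)/M\big).$$

*(iii) Uniformly in $\rho\in[0,1]$, w.o.p. $|\bar h_t(x)|\le M^3T^{1/2}$ for all $t\le T$ and $|x|\le C_1T$, for any fixed $C_1$.*

*Proof.* Replace $\theta$ by $z\theta$ and expand by Duhamel's formula. The coefficient of $z^\ell$ in an expectation is a signed combination, of total mass at most $T^{C\ell}$, of the same expectation for TASEPs with at most $\ell$ extra arrows at deterministic places. Each extra arrow changes heights by at most $2$. By (3.2), such a process stays within $2\ell$ of the unperturbed TASEP.

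(i) By Poisson bounds, it suffices to treat integer times with $t-s\ge M^3$, and increments of size at most $T^2$. The probability that the increment takes a given value is a matrix element between two indicator functions of norm one in $L^2(\mu)$. By Lemma 11 it extends to a holomorphic function of $z\in\mathcal U$, bounded by one. If the value violates the claimed bound, (T1) shows that the coefficients of order $\ell\le\ell_0=\lceil M^{3/2}\rceil$ are at most $T^{C\ell}e^{-cM^3}$. Apply (5.2) and a union bound.

(iii) By particle–hole symmetry we may take $\rho\ge1/2$. In the stationary TASEP a tagged particle moves as a Poisson process of rate $1-\rho$ [Li], and the height at its position drops by one at each of its jumps. Since $h_t$ is a random walk in space, the bound with half the constant fails with probability at most $T^Ce^{-cM^6}$. Now argue as in (i).

(ii) For $w\ge Ct$ use a Poisson bound. Otherwise fix $y$ with $|y-\chi t|=w$. We have
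$$\mathbb P(X_t=y)=\frac{\operatorname{Cov}(\eta_0(0),\eta_t(y))}{\rho(1-\rho)},$$
which extends to a bounded holomorphic function on $\mathcal U$.

Consider a TASEP with $\ell$ extra arrows. Let $h$ be its height without the second-class particle, and $h'=h+2\cdot\mathbf 1_{[X,\infty)}$ its height with it. Let $h^{\rm r}_t(y)$ and $h^{\rm l}_t(y)$ be the maxima of $h_0(x)-d(0,x;t,y)$ over $x\ge0$ and over $x<0$. We claim that
$$h_t\le h_t^{\rm r}+C\ell\ \text{ on }[X_t,\infty),\qquad h_t\le h_t^{\rm l}+C\ell\ \text{ on }(-\infty,X_t).$$
These bounds hold at time $0$ with no error. An extra arrow moves $X$ by at most $R$ and heights by at most $2$, so it costs at most $2R+2$. Now let $[s,t]$ contain no extra arrow. If $y\ge X_t$, a maximizer in (3.2) for $h'_t(y)$ lies in $[X_s,\infty)$ and is also a maximizer for $h_t(y)$. If $y<X_t$, a maximizer for $h_t(y)$ lies in $(-\infty,X_s)$. In both cases the bound propagates with no loss, which proves the claim.

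So on $\{X_t=y\}$, both $h^{\rm r}_t(y)$ and $h^{\rm l}_t(y)$ are within $C(\ell+1)$ of the unperturbed height. By Lemma 4 this has probability at most $Ce^{-cw^3/t^2}$ when $\ell+1\le cw^2/t$. Apply (5.2) with $\ell_0=\lfloor c'w^3/(t^2M)\rfloor$ and sum over $y$. ∎

**Lemma 13.** *Let $T^{2/3}M^{3/4}\le w\le T$, and let $I$ be an interval of length at most $C_1w$. Consider two product initial conditions built from the same uniform variables. Assume that their densities are everywhere within $a\le w/(TM^{0.6})$ of $\rho$, and that their heights agree on $I$. Then w.o.p. the heights agree at all $(t,x)$ such that $t\le T$ and $x-\chi t$ is at distance at least $w$ from $I^c$.*

*Proof.* It suffices to compare each initial condition with the one whose density is reset to $\rho$ outside $I$. Pass from the latter to the former one site at a time, in order of increasing distance $y$ from $I$. Sites with $y>T^2$ are negligible by finite speed of propagation.

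Each step creates at most one second-class particle. Its initial environment has a density with respect to $\nu_\rho$ of second moment at most $\exp(Ca^2(w+y))$. By Lemma 12(ii) and Cauchy–Schwarz, it strays by $(w+y)/2$ from its characteristic before time $T$ with probability at most
$$T^C\exp\Big((w+y)\Big(Ca^2-\frac{cw^2}{T^2M}\Big)\Big)\le T^Ce^{-cM^{5/4}}.$$
So w.o.p. none of these particles enters or crosses the region considered. ∎

### 5.3. Survival in both time directions

The next estimate is the reason for universality. Its exponent $2$ exceeds the exponent $5/3$ of the space-time volume $T\times T^{2/3}$.

Let $\lambda\ge M^{20}$ and $\sigma_j=T^{0.01}\lambda^j$ for $0\le j\le J$. Let $s\in[\sigma_J,T-\sigma_J]$. Given a real schedule, call $j<J$ *free* if $\theta(t)=0$ whenever $\sigma_j<|t-s|<\sigma_{j+1}$.

**Lemma 14.** *Let $b$ have law $\nu_\rho$, and let $\pi,\pi'$ permute the sites of $[x,x+R]$. Run $b$ and $\pi'b$ forward from time $s$ with common arrows. Run $b$ and $\pi b$ backward from time $s$ with independent common arrows. If $q$ indices are free, the probability that neither pair has merged within time $\sigma_J$ is at most $(M^{25}\lambda^{-2})^q+O(T^{-A})$, for every $A$.*

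*Proof.* **Step 1: a consequence of forward survival.** Fix a free $j$, and put
$$\sigma=\sigma_j,\qquad \tau=\sigma_{j+1}-\sigma_j,\qquad m=M^2\sigma^{1/3},\qquad x_0=x+\chi\sigma .$$
Let $h,h'$ be the two forward heights at time $s+\sigma$. Both have increments of law $\nu_\rho$. There are at most $R+1$ discrepancies, so $|h-h'|\le C$. Changing $b$ into $\pi'b$ one site at a time and using Lemma 12(ii), we see that w.o.p. $h=h'$ outside $I=[x_0-M\sigma^{2/3},x_0+M\sigma^{2/3}]$.

During the next $\tau$ units of time the dynamics is the TASEP. Let $D_y$ refer to this time interval. If the two heights still differ at some $y$ at its end, one of them has a maximizer for $y$ in $I$. Hence
$$h+D_y\le\max_I\,(h+D_y)+C\quad\text{everywhere}. \tag{5.3}$$
By Lemma 4 and a union bound, w.o.p. every such $y$ satisfies $|y-x_0-\chi\tau|\le2M\tau^{2/3}$.

Let $\delta=3M\tau^{-1/3}$. Take an independent pair as in (T3) with densities $1-\rho\pm\delta$, and let $W^\pm$ be its dual evolutions over this time interval. By Lemma 4, w.o.p. the maximizers for $W^\pm(x')$ are within $M\tau^{2/3}$ of $x'+\chi\tau\pm6M\tau^{2/3}$. By (3.3), on $|x'-x_0|\le M\tau^{2/3}$ the increments of $D_y$ lie between those of $W^-$ and those of $W^+$.

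The walks $h+W^\pm$ have drift $\pm2\delta$. So w.o.p. they oscillate by at most $Cm$ on $I$, and the same is then true of $h+D_y$. Define
$$W_j(\xi)=\begin{cases}W^-(x_0+\xi)-W^-(x_0),&\xi\ge0,\\ W^+(x_0+\xi)-W^+(x_0),&\xi\le0.\end{cases}$$
Then $W_j(\xi)\le D_y(x_0+\xi)-D_y(x_0)$. Also, by Lemma 12(i), w.o.p. $h(x_0+\xi)-h(x_0)$ is within $Cm$ of $b(x+\xi)-b(x)$. So w.o.p. (5.3) implies
$$b(x+\xi)-b(x)\le-W_j(\xi)+Cm\qquad\text{for }|\xi|\le\tau^{2/3}.$$
By (T3), the two halves of $W_j$ are independent random walks.

**Step 2: three ordered walks.** Apply Step 1 to the backward evolution of $-b$, which has density $1-\rho$. It produces a walk $W_j'$. Outside a negligible event, survival in both directions implies that for every free $j$
$$W'_j(\xi)-Cm\le b(x+\xi)-b(x)\le-W_j(\xi)+Cm\qquad\text{for }|\xi|\le\tau^{2/3}. \tag{5.4}$$
The walks $W_j,W'_j$ are built from disjoint sets of clocks and from fresh data. They are therefore independent of each other and of $b$. The three walks in (5.4) have densities within $\delta$ of $\rho$.

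W.o.p. the three walks are within $Cm$ of each other at $\xi=\pm\sigma_j^{2/3}$. Thus (5.4) implies the event $E_j$ that the same inequalities hold, with a larger constant, for their increments over the next $n_j=\sigma_{j+1}^{2/3}/M^4$ steps on each side. These ranges are disjoint for different $j$, so the events $E_j$ are independent.

We may change all the densities to $\rho$ at the cost of a constant factor and a negligible term. Indeed, the likelihood ratio is bounded when the centred sums are at most $M\sqrt{n_j}$.

**Step 3: non-collision.** Start three independent walks of density $\rho$ with positive even gaps of order $m$. Let $a_n$ be the probability that no two of them meet in $n$ steps. They cannot cross without meeting, and their Vandermonde determinant is a martingale. Its expectation on the event of no meeting is therefore at most $Cm^3$.

If $c_1$ is small, the probability that some gap at time $n$ lies in $(0,c_1\sqrt n)$ is at most $1/4$, conditionally on the first $n/2$ steps. By Markov's inequality,
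$$a_n\le Cm^3n^{-3/2}+\tfrac14a_{n/2}.$$
Since $2^{3/2}<4$, induction over powers of two gives $a_n\le Cm^3n^{-3/2}$. The two sides are independent, so $\mathbb P(E_j)\le Cm^6n_j^{-3}\le M^{25}\lambda^{-2}$. ∎

### 5.4. The comparison

Write $\mathbb E^p$ and $\mathbb E^0$ for the process with rates $p$ and for the TASEP, both started from $\nu_\rho$.

**Proposition 15.** *Let $f$ be a function of $\eta_0|_{[-T,T]}$ with values in $[0,1]$, and let $H$ be $Z$ or $Z^*$. For $T$ large and all $r$,*
$$\mathbb E^p[f;\,H\le r]\le\mathbb E^0[f;\,H\le r+3/M]+\exp(-M^{0.9}).$$
*The same holds with $\mathbb E^p$ and $\mathbb E^0$ exchanged.*

*Proof.* **Step 1: reduction to a matrix element.** Let $n=\lceil T^{0.01}\rceil$ and $t_i=iT/n$ for $0\le i\le n$. Let $\Gamma$ be the set of times at distance more than $T^{0.95}$ from every $t_i$.

Couple the schedules $1$ and $\mathbf 1_\Gamma$ by using the same arrows during $\Gamma$. On each component of $\Gamma$, the distance between the heights grows by at most $M^2$, by Proposition 3. On each component of its complement, it grows by at most $CM^2T^{0.95/3}$, by Lemma 12(i). The total is $o(T^{1/3}/M)$. By Lemma 12(i) again, restricting the supremum in $Z^*$ to the times $t_i$ changes it by $o(1/M)$, and we may assume $|r|\le M^3$.

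Let $r'=r+3/(2M)$. We define indicator functions $g_0,\dots,g_n$ of a height function.

- If $H=Z^*$, then $g_i$ indicates that $|h-\Pi_\rho(t_i,\cdot)|\le r'T^{1/3}$ within distance $T^{2/3}$ of $\chi t_i$.
- If $H=Z$, then $g_i=1$ for $i<n$, and $g_n$ indicates that $-M^3\le T^{-1/3}(h-\Pi_\rho(T,\cdot))(\chi T)\le r'$.

Let $h_0(0)$ be uniform on the set $V$ of even integers in $[-T^{1/3}/M,T^{1/3}/M]$, and put
$$\Phi(\theta)=\mathbb E_\theta\Big[f\prod_ig_i(h_{t_i})\Big]=|V|^{-1}\big\langle f\,\mathbf 1_{h(0)\in V},\ g_0U_1g_1\cdots U_ng_n\big\rangle_\mu .$$
Here $U_i$ is the propagator of the schedule $\theta$ on $[t_{i-1},t_i]$. It suffices to show that $|\Phi(\mathbf 1_\Gamma)-\Phi(0)|\le\frac12\exp(-M^{0.9})$. Since $\|g_n\|^2\le CM^3T^{1/3}$, Lemma 11 gives
$$|\Phi(\theta)|\le CM^2\qquad\text{for schedules with values in }\mathcal U. \tag{5.5}$$

**Step 2: one derivative.** For $s\in\Gamma$, let $\Phi_s(\theta)$ be the same matrix element with $B$ inserted at time $s$. Then
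$$\frac{d}{dz}\Phi(z\mathbf 1_\Gamma)=\int_\Gamma\Phi_s(z\mathbf 1_\Gamma)\,ds,$$
and $|\Phi_s(\theta)|\le T^C$ for schedules with values in $\mathcal U$. Set $\ell_0=\lceil M^{0.95}\rceil$, $J=20\ell_0$ and $\lambda=T^{0.94/J}$, so that $\sigma_J=T^{0.95}$ and $\lambda\ge M^{20}$. We claim that
$$|\Phi_s(\theta)|\le T^{-1.11}\qquad\text{if $\theta$ is real and at most $\ell_0$ indices are not free}. \tag{5.6}$$

Apply (5.1) to each $B_x$. The factor on the left is an expectation for the backward process, and the factor on the right is an expectation for the forward process. No $t_i$ lies within $\sigma_J$ of $s$. So, with the couplings of Lemma 14, the product of the two differences vanishes unless both pairs survive for time $\sigma_J$.

For each realization, at most $2|V|$ vertical shifts contribute, because of the factor $\mathbf 1_{h(0)\in V}$. The term of $B_x$ is therefore at most a constant times the probability in Lemma 14. With $q\ge0.95J$ and $M^{25J}=T^{o(1)}$, this is at most $T^{-1.786+o(1)}$.

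If $|x-\chi s|>2MT^{2/3}$, the term is $O(T^{-A})$. Indeed, by Lemma 12(ii) the forward discrepancies then stay on one side of the windows seen by the $g_i$. Summing over $x$ gives $T^{2/3-1.786+o(1)}$, which proves (5.6).

**Step 3: all derivatives up to order $\ell_0$.** Split $\Gamma$ into $J+2$ pieces according to the position of $|t-s|$ among the $\sigma_j$. For a set $S$ of at most $\ell_0$ pieces, let $G_S(z)=\Phi_s(z\mathbf 1_S)$. It is at most $T^C$ on $\{|z|<r_0\}$, and by (5.6) it is at most $T^{-1.11}$ on $[0,r_0/2]$.

On that interval, $G_S$ is within $T^{-2}$ of its Taylor polynomial of degree $\lceil CM\rceil$. By Markov's inequality for derivatives of polynomials, its coefficient of order $\ell\le\ell_0$ is at most
$$2(CM^2)^{\ell}\,T^{-1.11}=T^{-1.11+o(1)}.$$

Now give each piece its own variable. A monomial of degree $\ell$ in the expansion of $\Phi_s$ involves at most $\ell$ pieces. By inclusion–exclusion, the coefficient of $z^\ell$ in $\Phi_s(z\mathbf 1_\Gamma)$ is a signed sum of at most $3^{J+2}=T^{o(1)}$ coefficients of functions $G_S$ with $|S|\le\ell$.

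Integrating over $s$, we find that the coefficients of $\Phi(z\mathbf 1_\Gamma)-\Phi(0)$ up to order $\ell_0$ are at most $T^{-0.1}\le2^{-\ell_0}$. By (5.5) and (5.2), $|\Phi(\mathbf 1_\Gamma)-\Phi(0)|\le CM^22^{-c\ell_0}$, which is enough. ∎

*Proof of Proposition 6.* By Lemma 13 with $w=T^{2/3}M^{3/4}$, w.o.p. the localization does not change $Z$ or $Z^*$. This holds for the rates $p$ and for the TASEP. So we may use the localized law.

Apply Proposition 15 to $f=\min(1,e^{-M^{0.8}}\mathcal D)$. By (4.1), the truncation removes a mass of at most $\exp(CM^{3/4}-M^{0.8})$. Hence the distribution functions of $Z$ and $Z^*$ for the two dynamics agree, up to a shift of $3/M$ and an error of $\exp(-M^{0.7})$. With Lemma 5, this proves (b), and (a) for $s\le M^3$. For $s>M^3$, Lemma 12(i) and (4.1) show that $Z^*\le s$ w.o.p. ∎

## 6. Barriers

### 6.1. The hydrodynamic scale

**Lemma 16.** *Fix $C_1$. Let $\varphi$ be a $C^{1,1}$ function on $[0,C_1n]\times\mathbb R$, with $|\partial_x\varphi|\le1$ and second derivatives bounded by $C_1n^{-3/4}$. Assume that*
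$$\partial_t\varphi+\tfrac12\big(1-(\partial_x\varphi)^2\big)\ge0\qquad\text{and}\qquad h_0\le\varphi(0,\cdot).$$
*Then w.o.p. at scale $n$, the process on $\mathbb Z$ satisfies $h_t(x)\le\varphi(t,x)+n^{4/5}$ for $t\le C_1n$ and $|x|\le n^2$. The analogous lower bound holds when the two assumed inequalities are reversed.*

*Proof.* Let $\Delta=n^{1/2}$ and $\epsilon=n^{1/4}\log^4n$. Suppose that $h\le\varphi+e$ within distance $C\Delta$ of $x$ at a time $t_0\in\Delta\mathbb N$. At time $t_0$, start a stationary process $g$ with slope $\partial_x\varphi(t_0,x)$ and with $g_{t_0}(x)=\varphi(t_0,x)+e+\epsilon$.

By Taylor's formula and Hoeffding's inequality, w.o.p. $g$ is above $h$ within distance $C\Delta$ of $x$. By Proposition 3, Lemma 12(iii) and the differential inequality, $h_t(x)\le\varphi(t,x)+e+3\epsilon$ for $t\in[t_0,t_0+\Delta]$. Iterate $C_1n^{1/2}$ times on shrinking intervals. The lower bound is proved in the same way. ∎

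In the rest of this section $h$ starts from $-|x|$. Let $U=u$ for $|x|\le t$, and $U=-|x|$ otherwise. This is a $C^{1,1}$ solution of the equation for $t>0$, and $u\le U\le -|x|$. Apply Lemma 16 to $U(t+n^{3/4},x)$ for dyadic $n$, and use finite speed of propagation for $|x|>n^2$. W.o.p.,
$$h_t(x)\ge u(t,x)-Ct^{4/5}\qquad\text{for all }t\in[T^{1/5},T]\text{ and all }x. \tag{6.1}$$

### 6.2. The fluctuation scale

Cover a wide window by $O(s)$ windows of width $T^{2/3}$. Then Proposition 6(a) with $K=0$ and Hoeffding's inequality give the following, for a stationary process and any fixed $C_1$:
$$\mathbb P\Big(\sup_{t\le T,\ |x-\chi t|\le C_1sT^{2/3}}|\bar h_t(x)|>sT^{1/3}\Big)\le C_As^{-A},\qquad1\le s\le T^{1/3}. \tag{6.2}$$
Fix $\rho$, and write $y=x-\chi t$ and $\xi=yt^{-2/3}$. Note that $u=\Pi_\rho-y^2/(2t)$. For a constant $\beta\ge1$, define
$$\psi=\beta\,T^{1/6}t^{1/6}+t^{1/3}(1+\xi^2)^{3/4},\qquad\varphi=u-\psi .$$

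**Lemma 17.** *For every $\varepsilon>0$ there is $\beta$ such that, for $T$ large, with probability at least $1-\varepsilon$ we have $h>\varphi$ on $[T^{1/5},T]\times\mathbb Z$.*

*Proof.* Let $Q=\psi/t^{1/3}$. Then $Q\ge\beta(T/t)^{1/6}$ and $|\xi|\le Q^{2/3}$. By (6.1), a contact between $h$ and $\varphi$ can occur only where $Q\le Ct^{7/15}$. There $t\ge T^{1/4}$, and the slope $\partial_x\varphi$ is $2\rho-1+o(1)$.

A computation gives
$$\kappa:=-\partial_t\varphi-\tfrac12\big(1-(\partial_x\varphi)^2\big)=\partial_t\psi+\frac xt\,\partial_x\psi+\tfrac12(\partial_x\psi)^2\in\Big[\frac{\psi}{6t},\frac{C\psi}t\Big].$$

Fix a point $(t,x)$ where contact is possible. Put $\Delta=t/Q$ and $s=Q^{1/3}$, so that $s\Delta^{1/3}=t^{1/3}$ and $s\le\Delta^{1/3}$. Let $P$ be the plane with the same value and slope as $\varphi$ at $(t,x)$. Let $\rho'$ be its density and $\chi'$ its characteristic speed. With $\zeta=x'-x-\chi'(t'-t)$, define
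$$\text{the block: }\{t-\Delta\le t'\le t,\ |\zeta|\le s\Delta^{2/3}\},\qquad\text{the cell: }\{t-c_0\Delta\le t'\le t,\ |\zeta|\le\Delta^{2/3}\}.$$

Since $|\chi'-\chi|\le CQ^{2/3}t^{-1/3}$, the coordinate $y$ varies by at most $CQ^{-1/3}t^{2/3}$ in the block. In the coordinates $(t,y)$, the derivatives $\varphi_{yy},\varphi_{ty},\varphi_{tt}$ are bounded there by constants times $t^{-1}$, $Q^{2/3}t^{-4/3}$ and $Q^{4/3}t^{-5/3}$. Hence, in the block,
$$\varphi=P+\kappa\,(t-t')+O(Q^{-2/3}t^{1/3}),\qquad \tfrac16t^{1/3}\le\kappa\Delta\le Ct^{1/3}. \tag{6.3}$$
We fix $c_0$ small enough that $\varphi\le P+t^{1/3}/20$ in the cell for all large $\beta$.

At time $t-\Delta$, start a process $g$ from the kinked law with parameters $(\rho',1,\Delta)$. Place its apex at $\zeta=0$, at height $P+t^{1/3}/12$. Initially $g$ lies below two stationary processes of densities $\rho'\pm\Delta^{-1/3}$. Use Proposition 3, (3.1) and (6.2) for the upper bound, and Proposition 6(a) for the lower bound. Outside an event of probability $C_As^{-A}$,
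$$g\le P+\big(\tfrac1{12}+\tfrac1{50}\big)t^{1/3}-2\Delta^{-1/3}|\zeta|\ \text{ in the block},\qquad g\ge P+\big(\tfrac1{12}-\tfrac1{50}\big)t^{1/3}\ \text{ in the cell}.$$
By (6.3), we then have $g\le\varphi$ on the bottom and sides of the block, and $g\ge\varphi+t^{1/3}/100$ in the cell.

On this event the first contact cannot occur in the cell. Indeed, up to the first contact $h\ge\varphi-2$ everywhere. Proposition 3, applied to the block truncated at that time, gives $h\ge g-2-\log^2T>\varphi$ in the cell.

Finally, the region where $t\asymp2^{-j}T$ and $Q\asymp2^i$ is covered by $C2^{3i}$ cells, and it is empty unless $2^i\ge c\beta2^{j/6}$. For $A$ large, the sum of the failure probabilities over all cells tends to $0$ as $\beta\to\infty$. ∎

*Proof of Proposition 7.* Fix $\varepsilon>0$ and take $\beta$ from Lemma 17. Choose $\delta\in(0,\varepsilon)$ with $(\beta+1)\delta^{1/6}\le\varepsilon$. Measure time $\tau$ in units of $T$, the coordinate $y$ in units of $T^{2/3}$, and heights above $\Pi_\rho$ in units of $T^{1/3}$. For $\tau\in[\delta,1]$, the barrier satisfies
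$$\varphi\ge-\frac{y^2}{2\tau}-(\beta+1)\tau^{1/6}-\delta^{-2/3}|y|^{3/2}.$$
At time $\tau=\delta$, start $g$ from the kinked law with parameters $(\rho,K,(1-\delta)T)$, with its apex at $y=0$ and height $-2\varepsilon$. We compare $g$ with $h$ on $[\delta,1]\times[-\Lambda,\Lambda]$, choosing first $\Lambda$ and then $K$ large.

Given $\Lambda$, if $K$ is large then $g\le\varphi$ on the bottom with probability at least $1-\varepsilon$.

For the side $y=\Lambda$, note that $g$ initially lies below a stationary process of slope $-\Lambda/\tau'$, for every $\tau'\in[\delta,1]$, once $K$ is large. By (3.1), (6.2) and Proposition 3, with probability tending to one as $\Lambda\to\infty$,
$$g(\tau,\Lambda)\le-\frac{\Lambda^2}{\tau'}+\frac{\Lambda^2(\tau-\delta)}{2\tau'^2}+\Lambda\qquad\text{for all }\tau\in[\delta,1].$$
For $\tau'=\tau$, the right side is at most $-\Lambda^2/(2\tau)-\delta\Lambda^2/2+\Lambda$. Using a finite set of values of $\tau'$, depending only on $\delta$, we obtain
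$$g(\tau,\Lambda)\le-\frac{\Lambda^2}{2\tau}-\frac{\delta\Lambda^2}4+\Lambda\qquad\text{for all }\tau\in[\delta,1].$$
This is below $\varphi$ if $\Lambda$ is large. The other side is symmetric.

By Lemma 17 and Proposition 3, $h(1,0)\ge g(1,0)-o(1)$ with probability at least $1-4\varepsilon$. Apply Proposition 6(b) to $g$, and let $K\to\infty$ and then $\varepsilon\to0$. ∎

## 7. The two shocks and the leftmost particle

In this section $h$ is the process on the segment. We move the origin to the point $(x_*,\vee(x_*))$, so that $\vee(x)=|x|$. Reflecting space and exchanging particles with holes preserves the dynamics. Every statement about the leftmost particle therefore has a counterpart for the rightmost hole.

### 7.1. Two estimates at scale $n$

**Lemma 18.** *Let $V$ be the maximum of $\vee$ and finitely many planes with densities in $[0,1]$. Assume that $h_0\in\mathcal A_{2n}$ and $h_0\le V(0,\cdot)+n^{4/5}$. Then w.o.p. at scale $n$, $h_t\le V(t,\cdot)+3n^{4/5}$ for all $t\le C_1n$.*

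*Proof.* The function $\vee$ is itself the maximum of two planes, of densities $0$ and $1$. So $V$ solves the equation almost everywhere. Mollify it in space and time at scale $n^{3/4}$. By Jensen's inequality, the result satisfies the differential inequality of Lemma 16, and it is within $Cn^{3/4}$ of $V$.

Lemma 16 therefore applies to the process $h'$ on $\mathbb Z$ started from $h_0$. This process never goes below $\vee$. On the other hand, $h=\vee$ outside the segment, and w.o.p. outside $[-Cn,Cn]$. By Proposition 3, $h\le h'+\log^2n$. ∎

A bound on heights cannot rule out a few particles far behind the others. The next lemma does.

**Lemma 19.** *Let $x(t)\le0$ move at a constant speed $v_0\in[0,1)$ during a time interval of length at most $C_1n$. There are $c,C>0$ such that the following holds w.o.p. at scale $n$. If there are at most $2n^{4/5}$ particles to the left of $x(t)$ throughout the interval, then the lag of the leftmost particle behind $x(t)$, after time $t$ has elapsed, is at most*
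$$(\text{initial lag}-ct)_++Cn^{9/10}.$$

*Proof.* Fix $v\in(v_0,1)$ and cut time into intervals of length $n'=n^{9/10}$. In one such interval the lag grows by at most $Cn'$, by finite speed of propagation. It remains to show that it decreases by $cn'$ when it starts above $C_2n'$, for a large constant $C_2$.

Let $x_0$ be the position of the leftmost particle at the start of the interval, and keep only the particles in $[x_0,x_0+C_2n']$. There are at most $2n^{4/5}$ of them. W.o.p., removing the others changes nothing to the left of $x_0+n'$ during the interval.

Insert the retained particles one at a time. Let $X_j$ be the second-class particle by which the system with $j$ particles differs from the one with $j-1$. We claim that w.o.p., for all $j$ and $t\le n'$,
$$X_j(t)\ge x_0+vt-j\log^2n .$$

Assume this for all smaller indices. While $X_j$ is more than $R$ below the line $x_0+vt-(j-1)\log^2n$, no other particle is within reach. It then moves as a random walk of drift one, except that jumps across the left wall are suppressed. During such an excursion, $\exp(-a(X_j(t)-vt))$ is a supermartingale for a small fixed $a>0$. Each excursion starts at depth at most $2R$, so it reaches depth $\log^2n$ with probability at most $Ce^{-a\log^2n}$. W.o.p. there are polynomially many excursions, and the claim follows.

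Since $n^{4/5}\log^2n=o(n')$, the leftmost particle advances by at least $(v-o(1))n'$. ∎

*Proof of Proposition 8.* A function in $\mathcal A_n$ lies below $\max(\vee,n)$. Apply Lemma 18 with $V=\max(\vee,\,n-t/2)$. For $t\in[2n,C_0n]$ we get $h_t(0)\le3n^{4/5}$. This means that at most $2n^{4/5}$ particles lie to the left of $0$, and at most that many holes to its right.

At time $2n$ the leftmost particle is to the right of $-Cn$. By Lemma 19 with $v_0=0$, it is to the right of $-Cn^{9/10}$ at time $C_0n$, provided $C_0$ is large. The same argument applies to the rightmost hole. ∎

### 7.2. Proof of Proposition 9

By Lemma 12(i), w.o.p. $h^\rho(0)>0$ at the first integer time after $T-N^{1/2}$. Let $S$ be the first later integer time at which $h^\rho(0)\le0$. W.o.p. $|h_S^\rho(0)|\le\log^2N$.

We carry out the argument for each deterministic integer $S$ with $|S-T|\le N^{1/2}$, and take a union bound. The condition $|h_S^\rho(0)|\le\log^2N$ is used only after intersecting with the events below, each of which holds w.o.p.

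Let $P$ be the plane of density $\rho$ with $P(S,0)=0$. By Lemma 12(iii), for the scales $n\in[N^{1/5},S]$ considered below,
$$|h^\rho-P|\le n^{0.6}\qquad\text{for }t\in[S-n,S],\ |x|\le Cn. \tag{7.1}$$
The plane $P$ meets $\vee$ at the two shocks
$$x_-(t)=-(1-\rho)(S-t),\qquad x_+(t)=\rho(S-t).$$
Fix a small constant $\delta>0$. For $n=2^{-j}S\ge N^{1/5}$, we prove by induction on $j$ that at time $S-n$:

- **(a)** $h\le h^\rho+j\log^2N$ on $[x_-+\delta n,\ x_+-\delta n]$;
- **(b)** $h=\vee$ outside $[x_--\delta n,\ x_++\delta n]$.

For $j=0$, (a) holds on the segment because $h_0\le\wedge\le h_0^\rho$, and outside the segment by (7.1). Property (b) holds because $(1-\rho)T\ge N-k$ and $\rho T\ge k$. Now assume (a) and (b) at time $S-n$, and consider $t\in[S-n,S-n/2]$.

**Step 1: the shocks sharpen.** Let $P_-$ be the plane of density $\rho/2$ which passes $4\delta n$ above the left shock at time $S-n$. Define $P_+$ in the same way at the right shock, with density $(1+\rho)/2$. Let $V=\max(\vee,P,P_-,P_+)$. By (a), (b), (7.1) and the Lipschitz property, $h\le V+n^{4/5}$ at time $S-n$. By Lemma 18,
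$$h_t\le V(t,\cdot)+3n^{4/5}. \tag{7.2}$$
The difference between $P_-$ and the average of $P$ and $-x$ does not depend on $x$, and it decreases at rate $\rho^2/2$. A similar statement holds for $P_+$. Consequently $V=\max(\vee,P)$ at distance more than $C\delta n$ from the shocks, and everywhere once $t\ge S-n+C\delta n$.

**Step 2: no particle is left behind.** From time $S-n+C\delta n$ on, (7.2) leaves at most $2n^{4/5}$ particles to the left of $x_-(t)$. At that time the lag of the leftmost particle is at most $C'\delta n$, by (b) and finite speed of propagation.

The shock moves at speed $1-\rho<1$. If $\delta$ is small, Lemma 19 shows that the lag is at most $Cn^{9/10}$ at time $S-n/2$. The same holds for holes at the right shock. This proves (b) for $n/2$.

**Step 3: the middle is not disturbed.** Use the coordinate $y=x+\chi(S-t)$, in which the shocks are at $-\rho(S-t)$ and $(1-\rho)(S-t)$. Consider the strip
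$$y\in[-\rho n/2,\ (1-\rho)n/2],\qquad t\in[S-n,S-n/2].$$
It lies between the shocks, and its top corners are on them. For $\delta$ small, Step 1 gives $V=P$ on its sides. So $h\le P+3n^{4/5}$ there.

Let $I$ be the base of the strip, shortened by $\delta n/4$ at each end, and let $a=n^{-1/10}$. Define a process $g$ on $\mathbb Z$, started at time $S-n$, as follows. It equals $h^\rho+j\log^2N$ on $I$. To the left of $I$, delete particles of $h^\rho$ independently to reach density $\rho-a$. To the right of $I$, add particles independently to reach density $\rho+a$.

Initially $g\ge h^\rho+j\log^2N$, so $g\ge h$ on the base of the strip by (a). Also, $g$ initially lies above a stationary process of density $\rho-a$ which agrees with it to the left of $I$, and above one of density $\rho+a$ which agrees with it to the right of $I$. By Proposition 3, (3.1) and Lemma 12(iii),
$$g\ge P+cn^{9/10}\qquad\text{within distance $\delta n/8$ of the sides of the strip}.$$
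So $g\ge h$ on the sides. In the rest of the strip, $g\ge h^\rho-\log^2N$ and $P\ge\vee+cn$. Hence $g\ge\vee$ in the whole strip, and $g\ge h$ wherever the strip meets a wall or leaves the segment.

Proposition 3 now gives $h\le g+\log^2N$ in the strip. By Lemma 13 with $w=\delta n/4$, we have $g=h^\rho+j\log^2N$ at distance at least $\delta n/2$ from the sides. This proves (a) for $n/2$ and completes the induction.

At the last step, (b) shows that $h_{S-n}\in\mathcal A_{2n}$ for some $n\in[N^{1/5},2N^{1/5}]$. By Proposition 8 and finite speed of propagation, w.o.p. the process then stays in $\mathcal A_{Cn}\subset\mathcal A_{N^{1/4}}$ up to time $3N$. ∎

## Appendix A. Proof of Proposition 3

The labelling argument follows the idea of [BM] and [DZ].

Let $\Delta=(h'-h)/2$. Moving to the right, $\Delta$ increases by one at each *positive* discrepancy and decreases by one at each *negative* one. Attach labels to the negative discrepancies in $I$, and update them as follows.

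- After an arrow contained in $I$ moves a discrepancy, reassign the labels so as to preserve their order.
- When such an arrow annihilates a negative discrepancy at $y$, delete a label chosen uniformly among those within distance $2R$ of $y$. Then reassign the others in order.
- After an arrow that crosses an end of $I$, give fresh labels to the negative discrepancies within distance $R$ of that end.

W.o.p. only polynomially many labels are ever created, and each label moves by bounded steps. The *level* of a label is the value of $\Delta$ at its position. For a label at distance at least $10R$ from the ends of $I$, the level changes by bounded amounts, and only in two ways.

1. An annihilation occurs within distance $2R$. The label is then deleted with probability at least $1/(4R+1)$.
2. The label and a positive discrepancy pass each other. Just afterwards they are within distance $R$.

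In the second case, let $y$ be the position of the label. By the sorting property, a bounded sequence of arrows in $[y-R,y+R]$ forces an annihilation there. With probability bounded below, the next arrows touching $[y-5R,y+5R]$ follow this sequence. The label stays in $[y-R,y+R]$ until the first annihilation, and we are then in the first case.

So after each change of level, the label has probability bounded below of being deleted within a bounded number of further changes. By the strong Markov property, the number of changes has an exponential tail. W.o.p., the level of every label therefore varies by at most $\frac14\log^2n$ in total while it is away from the ends of $I$.

Work on this event, and take $(t,x)\in D$. If there is no negative discrepancy in $(a(t),x]$, then $\Delta_t(x)\ge\Delta_t(a(t))$. Otherwise $\Delta_t(x)$ is at least the level of the rightmost label in $(a(t),x]$. Follow this label backward in time until it reaches the bottom of $D$ or comes within distance $10R$ of a side. At that moment its level is at least $\min_{\partial D}\Delta-C$. Hence
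$$\Delta_t(x)\ge\min_{\partial D}\Delta-C-\tfrac14\log^2n,$$
which proves the proposition. ∎
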